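\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcounter{para}[section]
\renewcommand{\thepara}{\thesection.\arabic{para}}
\newcommand{\Par}[1]{\par\medskip\noindent\refstepcounter{para}\textbf{(\thepara) #1}\ }
\newcommand{\Pf}{\par\smallskip\noindent\textbf{Proof.}\ }
\newcommand{\QED}{\hfill$\Box$\par}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Zp}{Z^{\mathrm{pr}}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\ot}{\otimes}
\begin{document}

\begin{center}
{\Large\bf Brou\'e's abelian defect group conjecture\\[0.2em]
is equivalent to its stable form}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\hrule
\begin{abstract}\noindent
Let $C$ be a non-trivial cyclic $p$-group. We show that, in residue characteristic $p$, every stable equivalence of Morita type between symmetric algebras, one of which has the group algebra of $C$ as a tensor factor, is induced by a derived equivalence. It follows that Brou\'e's abelian defect group conjecture is equivalent to the apparently weaker assertion that blocks with abelian defect groups are stably equivalent of Morita type to their Brauer correspondents. The proof uses gradings, infinitesimal automorphisms and the contraction of $N$-complexes.
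\end{abstract}
\hrule

\section{Introduction}

Brou\'e's Abelian Defect Group Conjecture \cite{Bro90} predicts that a block with abelian defect groups is determined, up to derived equivalence, by local data. We state it together with a weaker version.

\Par{Conjecture.} Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\cO$ be either $k$ or a complete discrete valuation ring with residue field $k$. Let $G$ be a finite group, let $A$ be a block of $\cO G$ with abelian defect group $P$, and let $B$ be its Brauer correspondent in $N_G(P)$. \emph{Brou\'e's Conjecture} asserts that $A$ and $B$ are derived equivalent. Its \emph{stable form} asserts that they are stably equivalent of Morita type.

The first assertion implies the second, by Rickard \cite{Ric91a}. Verifications of the conjecture usually proceed in the opposite direction. A stable equivalence is assembled from local information, see \cite{Rou01}, and is then lifted to a derived equivalence, often by Okuyama's method \cite{Oku}. This is the pattern behind the results on the defect group $C_3\times C_3$, such as \cite{KK} for principal blocks and \cite{KMN} for the Janko group $J_4$. The lifting step is carried out case by case, and needs detailed knowledge of the images of the simple modules.

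General lifting theorems have been available only for special classes of algebras. These include self-injective algebras of finite representation type \cite{Asa,CKL}, Frobenius-finite algebras \cite{HX}, and group algebras of abelian $p$-groups \cite{CR}. For Brauer graph algebras, stable equivalence of Morita type implies derived equivalence, but an individual equivalence need not lift \cite{LCLX}. Here we prove a lifting theorem with no hypothesis on the representation type, on the defect groups, or on the bimodule. Throughout, $C$ is a cyclic group of order $q=p^n>1$.

\Par{Theorem.}\label{lift} \emph{Let $A_0$ and $B$ be connected symmetric $\cO$-algebras, and let $M$ be a bimodule inducing a stable equivalence of Morita type between $A:=A_0\ot\cO C$ and $B$.}

\textbf{a)} \emph{The bimodule $M$ is stably isomorphic to a two-sided tilting complex. In particular, $A$ and $B$ are derived equivalent.}

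\textbf{b)} \emph{If $\cO=k$, then there is an isomorphism $B\cong B_0\ot kC$ under which this complex is $Y\ot kC$, for a two-sided tilting complex $Y$ of $A_0$-$B_0$-bimodules.}

\Par{Theorem.}\label{iff} \emph{Two connected symmetric $\cO$-algebras $A_0$ and $B_0$ are derived equivalent if and only if $A_0\ot\cO C$ and $B_0\ot\cO C$ are stably equivalent of Morita type.}

\Par{Corollary.}\label{broue} \emph{Let $A$ be a block of $\cO G$ with abelian defect group $P$, inertial quotient $E$ and Brauer correspondent $B$.}

\textbf{a)} \emph{Brou\'e's Conjecture holds for $A$ if and only if its stable form holds for the block $A\ot\cO C_p$ of $G\times C_p$. Hence, for each $\cO$, Brou\'e's Conjecture holds for all finite groups if and only if its stable form does.}

\textbf{b)} \emph{If $C_P(E)\neq\{1\}$, then every stable equivalence of Morita type between $A$ and $B$ is induced by a derived equivalence.}

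We do not prove Brou\'e's Conjecture itself. In particular, part b) says nothing about blocks with $C_P(E)=\{1\}$, such as the block of $J_4$ studied in \cite{KMN}.

For \emph{splendid} equivalences the analogue of part a) is a familiar consequence of the Brauer construction, applied at the factor $C_p$; see \cite{Ric96,Rou01}. An arbitrary bimodule has no such local structure, and the work below consists in finding a substitute.

Theorem \ref{iff} also bears on Rickard's question \cite{Ric98} of whether stable equivalences of Morita type pass to tensor products. Counterexamples were given in \cite{LZZ,BZ}; those in \cite{BZ} use the factor $kC_p$ and compare centres. For this factor, Theorem \ref{iff} says exactly when the answer is positive.

Applied to an abelian $p$-group, Theorem \ref{lift} recovers Dade's classification of endotrivial modules \cite{Dad}, and the lifting result of \cite{CR}. The direct factor $C$ cannot be replaced by a central subgroup. Indeed, two-sided tilting complexes over a local algebra are shifts of invertible bimodules \cite{RZ}, so a $3$-dimensional endotrivial $kQ_8$-module gives a stable self-equivalence which does not lift.

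\Par{Strategy.} Write $kC=k[z]/(z^q)$. This algebra has two kinds of symmetry: the scaling of $z$, and the infinitesimal translation $z\mapsto z+t$ with $t^q=0$. In Section \ref{setting} we transport both across $M$. They force $B$ to split off a factor $kC$, and force $M$ to come from a $q$-complex $X$ of $A_0$-$B_0$-bimodules. A $q$-complex can be contracted to an ordinary complex in $q$ ways, which we study in Section \ref{contraction}. In Section \ref{lifting} a dimension count shows that one contraction of $X$ is the tilting complex we want. The classification of finite simple groups is not used.

Several ingredients are borrowed. The transport of gradings is due to Rouquier \cite{Rou11}, and that of infinitesimal automorphisms is a variant of arguments in \cite{Rou11,Lin18}. Splitting off a truncated polynomial ring by means of a derivation goes back to the theory of differentiably simple rings \cite{Blo}. The vanishing of the projective centre of $A_0\ot kC_p$ is exploited in \cite{LZZ,BZ}. For contractions see \cite{Kap}, and for tensor products of $p$-complexes see \cite{Kho}.

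\Par{Notation.} Algebras and modules are finitely generated and $\cO$-free, and unadorned tensor products are over $\cO$. Modules are left modules, gradings are $\mathbb Z$-gradings, and ${}^\vee$ denotes the $\cO$-dual. An algebra is \emph{connected} if it has a single block. An $A$-$B$-bimodule is \emph{projective} if it is so over $A\ot B^\op$. We identify the stable category of a symmetric algebra with its bounded derived category modulo perfect complexes \cite{Ric89}, and call two complexes \emph{stably isomorphic} if they are isomorphic there. The \emph{projective centre} $\Zp(B)$ consists of those central elements which, as bimodule endomorphisms of $B$, factor through a projective bimodule.

An $A$-$B$-bimodule $M$ induces a \emph{stable equivalence of Morita type} if it is projective on each side, and $M\ot_BM^\vee\cong A$ and $M^\vee\ot_AM\cong B$ up to projective summands. For connected non-simple symmetric $k$-algebras $A$ and $B$ we use the following facts about such a bimodule.

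\textbf{(F1)} Up to projective summands $M$ is indecomposable. The structure maps $B\to\End_A(M)$ and $A\to\End_{B^\op}(M)$ are split injections of bimodules with projective cokernels; see \cite{Lin96}.

\textbf{(F2)} Left and right multiplication identify both $Z(A)/\Zp(A)$ and $Z(B)/\Zp(B)$ with the stable endomorphism ring of $M$; see \cite[Section 5]{Bro94}. Moreover, $\Zp(B)$ lies in the socle of $B$; see \cite[Section 4]{HHKM}.

\textbf{(F3)} Given a grading on $A$, there are gradings on $B$ and $M$ which make $M$ a graded bimodule; see \cite[Sections 4 and 6]{Rou11}.

\section{Contraction}\label{contraction}

\Par{Contracting a $q$-complex.} Let $\Lambda:=k[z]/(z^q)$, with $z$ in degree $1$, and let $\Gamma$ be a symmetric $k$-algebra, placed in degree $0$. A graded $\Gamma\ot\Lambda$-module is a graded $\Gamma$-module $X=\bigoplus_jX_j$ with an endomorphism $\partial$ of degree $1$ such that $\partial^q=0$. For $j\in\mathbb Z$ let $K_jX$ be the bounded complex
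$$\cdots\longrightarrow X_{j-q+1}\xrightarrow{\ \partial^{q-1}\ }X_j\xrightarrow{\ \partial\ }X_{j+1}\xrightarrow{\ \partial^{q-1}\ }X_{j+q}\xrightarrow{\ \partial\ }\cdots,$$
with $X_j$ in cohomological degree $0$. Up to shift, it depends only on $j$ modulo $q$.

The functor $K_j$ is exact, and $K_jX$ is acyclic if $X$ is free over $\Lambda$. Taking total complexes, we obtain a functor $K_j$ from the graded stable category of $\Gamma\ot\Lambda$ to $D^b(\Gamma)$. Similarly, $X\mapsto X_j$ induces a functor to the stable category of $\Gamma$.

\Par{Lemma.}\label{recog} \emph{Suppose that $X_j$ is projective for all $j\neq0$, that $K_jX$ is acyclic for $1\leq j\leq q-2$, and that $K_0X$ has cohomology only in degree $0$. Then $X$ is the direct sum of a projective module and the $\Gamma$-module $H^0(K_0X)$, placed in degree $0$.}

\Pf As a graded $\Lambda$-module, $X$ is a direct sum of Jordan blocks. Consider a non-free one, occupying the degrees $a,a+1,\ldots,b$, so that $b-a<q-1$. It contributes to the cohomology of $K_jX$ at the term $X_b$ if $b\equiv j$, and at the term $X_a$ if $a\equiv j+1$, modulo $q$. The first contribution lies in even and the second in odd cohomological degree.

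The acyclicity hypothesis gives $b\equiv0$ or $-1$, and $a\equiv1$ or $0$. The hypothesis on $K_0X$ excludes $a\equiv1$. Thus $a\equiv0$, and then $b\equiv-1$ is excluded because the block is not free. So $b\equiv0$, and the hypothesis on $K_0X$ forces $a=b=0$.

Removing projective summands does not affect the hypotheses, so assume that $X\neq0$ has none. Let $m$ be maximal with $X_m\neq0$, and suppose that $m>0$. All Jordan blocks ending in degree $m$ are free, so $\partial^{q-1}\colon X_{m-q+1}\to X_m$ is onto. It has a section, as $X_m$ is projective. The section extends to an embedding of a shift of $X_m\ot\Lambda$ into $X$. This module is projective and injective, a contradiction.

Next let $m$ be minimal with $X_m\neq0$, and suppose that $m<0$. Then $\partial^{q-1}$ is injective on $X_m$, so again $X_m\ot\Lambda$ embeds into $X$. Hence $X=X_0$. \QED

\Par{Endomorphism complexes.} Let $\cE:=\End_\Gamma(X)=\bigoplus_j\cE_j$, with its natural grading. The operators $\lambda(f):=\partial f$ and $\rho(f):=f\partial$ on $\cE$ commute. Since $q$ is a power of $p$, the operator $\delta:=\lambda-\rho$ satisfies $\delta^q=0$, and so makes $\cE$ a graded $\Lambda$-module. For a complex $Y$ of $\Gamma$-modules, $\End^\bullet_\Gamma(Y)$ denotes the total endomorphism complex.

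\Par{Lemma.}\label{count} \emph{Suppose that $\cE$ is the direct sum of a free graded $\Lambda$-module and a $\Lambda$-module $U$ concentrated in degree $0$. Then the complex
$$H:=\bigoplus_{j=0}^{q-1}\End^\bullet_\Gamma(K_jX)$$
has cohomology only in degree $0$, of dimension $2\dim_kU$.}

\Pf In the complexes $K_0X,\ldots,K_{q-1}X$ taken together, each $X_m$ occurs once as an even term and once as an odd term. Separating maps according to the parity of their source, we get
$$H^{2i}=\cE_{iq}\oplus\cE_{iq},\qquad H^{2i+1}=\cE_{iq+1}\oplus\cE_{(i+1)q-1}.$$
On terms of even and odd degree, respectively, the differential is
$$(f,g)\mapsto(\lambda f-\rho g,\ \lambda^{q-1}g-\rho^{q-1}f),\qquad
(a,b)\mapsto(\lambda^{q-1}a+\rho b,\ \lambda b+\rho^{q-1}a).$$
Put $\sigma:=\sum_{i=0}^{q-2}\lambda^i\rho^{q-2-i}$. In $\mathbb F_p[\lambda,\rho]$ we have $\delta^q=\lambda^q-\rho^q$, whence
$$\delta\sigma=\lambda^{q-1}-\rho^{q-1},\qquad\delta^{q-1}=\lambda^{q-1}+\rho\sigma=\lambda\sigma+\rho^{q-1}.$$
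Therefore the pairs $(f,f)$ and $(a,\sigma a)$ form a subcomplex isomorphic to $K_0\cE$. In the coordinates $g-f$ and $b-\sigma a$, the quotient complex is
$$\cdots\longrightarrow\cE_{-1}\xrightarrow{\ \delta\ }\cE_0\xrightarrow{\ \delta^{q-1}\ }\cE_{q-1}\xrightarrow{\ \delta\ }\cE_q\longrightarrow\cdots,$$
with $\cE_0$ in degree $0$. Both the subcomplex and the quotient have cohomology $U$ in degree $0$, and none elsewhere. \QED

\section{The setting}\label{setting}

From here up to and including (\ref{lifts}) let $\cO=k$, and let $A_0$, $A$, $B$ and $M$ be as in Theorem \ref{lift}. As $A$ is not semisimple, neither is $B$. By (F1) we may assume that $M$ is indecomposable.

\Par{Scaling and translation.} We identify $kC$ with $\Lambda$, and grade $A=A_0\ot\Lambda$ by placing $A_0$ in degree $0$. Using (F3), we fix compatible gradings on $B$ and $M$. At this point we know nothing about the grading of $B$; it may have components of negative degree.

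Let $R:=k[t]/(t^q)$, with $t$ in degree $1$. An automorphism of an $R$-algebra or $R$-module is called \emph{infinitesimal} if it is $R$-linear, preserves degrees, and is the identity modulo $t$. The translation fixing $A_0$ and mapping $z$ to $z+t$ is an infinitesimal automorphism of $A\ot R$.

\Par{Lemma.}\label{transport} \emph{Let $\alpha$ be an infinitesimal automorphism of $A\ot R$. Then there are infinitesimal automorphisms $\beta$ of the algebra $B\ot R$ and $\theta$ of the $R$-module $M\ot R$ such that
$$\theta(amb)=\alpha(a)\theta(m)\beta(b)\qquad(a\in A,\ m\in M,\ b\in B).$$
The same holds with $\beta$ given and $\alpha$ to be found.}

\Pf Let $M'$ be $M\ot R$ with the left action twisted by $\alpha$, and let $N:=\Hom_A(M,M')$. This is a graded $B\ot B^\op\ot R$-module, via $(bfb')(m)=f(mb)b'$. As $M$ is projective over $A$, the module $N$ is free over $R$, and $N/tN=\End_A(M)$. By (F1) we have $\End_A(M)=B\oplus Q$ with $Q$ projective. This may be taken to be a graded decomposition, since the structure map is homogeneous.

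The inclusion of $Q$ lifts to a graded map $Q\ot R\to N$. This map is injective, because it is injective modulo $t$ and both modules are free over $R$. Since $Q\ot R$ is an injective module, its image has a graded complement $B'$. Then $B'$ is free over $R$, and $B'/tB'\cong\End_A(M)/Q\cong B$.

Choose $v\in B'$ of degree $0$ mapping to $1\in B$. By Nakayama's Lemma and a comparison of dimensions, $v$ is a free generator of $B'$ over $B\ot R$, on each side. Hence the equation $bv=v\beta(b)$ defines an infinitesimal automorphism $\beta$, and
$$v(amb)=\alpha(a)v(m)\beta(b).$$
The reduction $\bar v$ of $v$ modulo $t$ is therefore a bimodule endomorphism of $M$. It differs from the identity by an element of $Q$ commuting with $B$, hence by an endomorphism factoring through the projective bimodule $M\ot_BQ$. As $M$ is indecomposable and not projective, $\bar v$ is an automorphism. Let $\theta$ be the $R$-linear extension of $v\circ\bar v^{-1}$.

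The last statement follows by symmetry. \QED

\Par{Centres.}\label{centres} We say that $u\in Z(A)\ot R$ and $w\in Z(B)\ot R$ \emph{correspond} if their actions on $M\ot R$ differ by a map factoring through a projective $A\ot B^\op\ot R$-module. By (F2), this defines a graded isomorphism
$$\bigl(Z(A)/\Zp(A)\bigr)\ot R\ \cong\ \bigl(Z(B)/\Zp(B)\bigr)\ot R.$$
Let $\alpha$, $\beta$, $\theta$ be as in Lemma \ref{transport}. Conjugating by $\theta$, we see that $\alpha(u)$ and $\beta(w)$ correspond whenever $u$ and $w$ do.

Now let $\alpha$ be the translation, and let $y\in Z(B)$ be an element of degree $1$ corresponding to $z$. Then $y$ is nilpotent, and
$$\beta(y)-y-t\in\Zp(B)\ot R.$$
We claim that $\Zp(B)=0$. Write $\beta\equiv\mathrm{id}+tD$ modulo $t^2$, where $D$ is a derivation of $B$. Then $D(y)\in1+\Zp(B)$. This is a unit, since $\Zp(B)$ is a proper ideal of the local ring $Z(B)$. Every $R$-algebra automorphism of $B\ot R$ preserves $\Zp(B)\ot R$, so $D$ preserves $\Zp(B)$. By (F2), the element $y$ annihilates $\Zp(B)$. Hence for $\pi\in\Zp(B)$ we get
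$$0=D(y\pi)=D(y)\pi+yD(\pi)=D(y)\pi,$$
so that $\pi=0$. The same argument, applied to $\alpha$ and $z$, gives $\Zp(A)=0$. We conclude that $y^q=0$ and $\beta(y)=y+t$.

\Par{Splitting $B$.} Put $B_0:=B/yB$. Applying $\beta$ and reducing modulo $y$ gives a homomorphism of graded algebras
$$B\longrightarrow B_0\ot R.$$
It maps $y$ to $t$, and modulo $t$ it is the natural projection. So it is onto. Since $y^q=0$, we have $\dim_kB\leq q\dim_kB_0$, and hence it is an isomorphism.

From now on we identify $B$ with $B_0\ot k[y]/(y^q)$. The algebra $B_0$ is connected. It is also symmetric: if $s$ is a symmetrising form on $B$, then $b\mapsto s(by^{q-1})$ is one on $B_0$. Note that the grading of $B_0$ may still be non-trivial.

\Par{Splitting $M$.}\label{splitM} We apply Lemma \ref{transport} again, this time starting with the automorphism $\beta$ of $B\ot R$ which fixes $B_0$ and maps $y$ to $y+t$. The resulting automorphism $\alpha$ maps $z$ to $z+t$, by (\ref{centres}). It fixes $A_0$, because $A_0$ is the degree $0$ component of $A\ot R$. So $\theta$ intertwines the two translations.

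Let $X:=M/zM$. This is a graded $A_0$-$B_0$-bimodule, on which $y$ induces an operator $\partial$ of degree $1$ with $\partial^q=0$. Applying $\theta$ and reducing modulo $z$ gives a map $M\to X\ot R$ of graded $A_0$-$B_0$-bimodules. It turns the action of $z$ into that of $t$, and the action of $y$ into that of $\partial+t$. It is onto by Nakayama's Lemma, and hence bijective, as $M$ is free over $\Lambda$. Thus
\begin{equation}\label{eqM}
M\cong X\ot\Lambda,\qquad\text{with $z$ acting as $1\ot z$, and $y$ as $\partial\ot1+1\ot z$.}
\end{equation}
In particular, $X$ is projective over $A_0$ and over $B_0$.

Let $\cE:=\End_{A_0}(X)$, with the operators $\lambda$, $\rho$ and $\delta$ of Section \ref{contraction}. By (\ref{eqM}) we have $\End_A(M)=\cE\ot\Lambda$, and the two actions of $y$ on this $B$-$B$-bimodule are $\rho+z$ and $\lambda+z$. Factoring out the image of the first, we obtain $\cE$, and the second becomes $\lambda-\rho=\delta$. Doing the same to the decomposition $\End_A(M)=B\oplus Q$ yields
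\begin{equation}\label{eqE}
\cE\cong B_0\oplus(\text{projective})\qquad\text{as graded $B_0\ot B_0^\op\ot\Lambda$-modules.}
\end{equation}
Here $B_0$ is embedded by the structure map, and $\delta$ vanishes on it.

Formula (\ref{eqM}) defines an exact functor from $A_0\ot B_0^\op\ot\Lambda$-modules to $A$-$B$-bimodules, which preserves projective modules. Hence Theorem \ref{lift} for $\cO=k$ follows once we show:

\begin{itemize}
\item[$(*)$] As an $A_0\ot B_0^\op\ot\Lambda$-module, $X$ is stably isomorphic to a two-sided tilting complex $Y$ of $A_0$-$B_0$-bimodules on which $\partial$ acts as zero.
\end{itemize}

\Par{The simple case.} Suppose that $B_0$ is simple. Then $X$ is a projective bimodule. By (\ref{eqM}), $M$ is free over $k[y]/(y^q)$ on $X\ot1$, so it is a projective $A_0$-$B$-bimodule. Hence $M\ot_BM^\vee$ is a projective $A_0$-$A_0$-bimodule, and so is its summand $A_0$. Thus $A_0$ is simple as well.

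It follows that $X\cong Y_0\ot J$, where $Y_0$ is an invertible bimodule and $J$ is a $\Lambda$-module. By (\ref{eqE}), the stable endomorphism ring of $J$ has dimension $1$. For a Jordan block of size $a$ this dimension is $\min(a,q-a)$, so $J$ is stably isomorphic to $k$ or to $\Omega k$. Hence $(*)$ holds with $Y=Y_0$ or $Y=Y_0[-1]$.

From now on we assume that $B_0$ is not simple. Then $B_0$ is an indecomposable non-projective bimodule, and no simple $B_0$-module is projective.

\Par{Removing the grading of $B_0$.} By (\ref{eqE}), the unit of the adjunction between $X\ot_{B_0}-$ and $\Hom_{A_0}(X,-)$ is a stable isomorphism. So $X\ot_{B_0}-$ is fully faithful from the graded stable category of $B_0$ to that of $A_0$. As $A_0$ lies in degree $0$, the latter is a direct sum of copies of the ungraded stable category, one for each degree.

Thus for each graded simple $B_0$-module $S$, the object $X\ot_{B_0}S$ is indecomposable and lies in a single degree $j(S)$. Moving $S$ up by $m$ degrees raises $j(S)$ by $m$. If there is a non-split extension of graded modules between $S$ and $S'$, then $j(S)=j(S')$. Hence $j$ is constant on the composition factors of an indecomposable graded module.

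Let $1=e_1+\cdots+e_r$ be a decomposition into orthogonal primitive idempotents of degree $0$ in $B_0$. Let $S_a$ be the head of $B_0e_a$, which lies in degree $0$, and put $j_a:=j(S_a)$. Considering the composition factors of $B_0e_b$, we find that $e_aB_0e_b$ is concentrated in degree $j_b-j_a$.

We now add $j_a-j_b$ to all degrees in $e_aBe_b$, and subtract $j_b$ from all degrees in $Me_b$. These are again compatible gradings, $y$ still has degree $1$, and (\ref{eqM}) and (\ref{eqE}) remain valid. So we may assume that $B_0$ is concentrated in degree $0$. Then each $X_j$ is an $A_0$-$B_0$-bimodule, projective on both sides, and Section \ref{contraction} applies to $X$.

\section{The lifting}\label{lifting}

\Par{The tilting complex.}\label{tilting} By (\ref{eqE}), the bimodule $\cE_0=\bigoplus_j\End_{A_0}(X_j)$ is the direct sum of $B_0$ and a projective bimodule. Hence exactly one of the summands $\End_{A_0}(X_j)$ is non-projective, and it is stably isomorphic to $B_0$. After shifting the grading of $M$, we may assume that this happens for $j=0$.

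The map $x\mapsto x\ot\mathrm{id}$ is a section of the evaluation map, so $X_j$ is a direct summand of $X_j\ot_{B_0}\End_{A_0}(X_j)$. Therefore $X_j$ is a projective bimodule for all $j\neq0$.

Consider the complexes of $B_0$-$B_0$-bimodules
$$H_j:=\End^\bullet_{A_0}(K_jX)\qquad(0\leq j\leq q-1).$$
By (\ref{eqE}) and Lemma \ref{count}, they have cohomology only in degree $0$, and
\begin{equation}\label{eqdim}
\sum_{j=0}^{q-1}\dim_kH^0(H_j)=2\dim_kB_0.
\end{equation}
Let $j\in\{0,q-1\}$. Then $X_0$ occurs exactly once as a term of $K_jX$, and all other terms are projective bimodules. So $H_j$ is stably isomorphic to $\End_{A_0}(X_0)$, and hence to $B_0$. It follows that $H^0(H_j)$ has $B_0$ as a direct summand.

These two values of $j$ exhaust the right hand side of (\ref{eqdim}). Hence $H^0(H_0)\cong B_0$, and $H_j$ is acyclic for $1\leq j\leq q-2$. For these $j$ the identity of $K_jX$ is null-homotopic, so $K_jX$ is acyclic.

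Put $Y:=K_0X$. This is a bounded complex of bimodules which are projective on each side. The algebra $H^0(H_0)$ is free over $B_0$ on an element $e$ commuting with $B_0$, so its identity is $ce$ for some $c\in Z(B_0)$. As $1=c^me^m$ for all $m$, the element $c$ is not nilpotent, and thus is a unit. Hence the structure map
$$B_0\longrightarrow\End^\bullet_{A_0}(Y)\cong Y^\vee\ot_{A_0}Y$$
is a quasi-isomorphism, and $Y\ot_{B_0}-\colon D^b(B_0)\to D^b(A_0)$ is fully faithful.

Since both algebras are symmetric, $Y^\vee\ot_{A_0}-$ is both left and right adjoint to this functor. So its image is a direct factor of $D^b(A_0)$. As $A_0$ is connected, the functor is an equivalence. Thus $Y$ is a two-sided tilting complex.

\Par{Comparing $X$ and $Y$.}\label{lifts} Let $\Gamma:=B_0\ot B_0^\op$, and let $W$ be a graded $\Gamma\ot\Lambda$-module which is stably isomorphic to the complex $Y^\vee\ot_{A_0}X$. For $j\neq0$, the component $W_j$ is stably isomorphic to the perfect complex $Y^\vee\ot_{A_0}X_j$, and so is projective. In $D^b(\Gamma)$ we have
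$$K_jW\cong Y^\vee\ot_{A_0}K_jX.$$
By (\ref{tilting}), this is zero for $1\leq j\leq q-2$, and is $B_0$ for $j=0$.

Lemma \ref{recog} now shows that $W$ is stably isomorphic to $B_0$, with $\partial=0$. Tensoring with $Y$ preserves perfect complexes, so we obtain stable isomorphisms
$$X\ \cong\ Y\ot_{B_0}Y^\vee\ot_{A_0}X\ \cong\ Y\ot_{B_0}W\ \cong\ Y.$$
This is $(*)$, and proves Theorem \ref{lift} for $\cO=k$.

\Par{Passing to $\cO$.} Let $\cO$ be a discrete valuation ring, let $A$, $B$ and $M$ be as in Theorem \ref{lift}, and denote reduction to $k$ by a bar. We have shown that $\bar M$ is stably isomorphic to a two-sided tilting complex $T_0$.

By Rickard's lifting theorem \cite{Ric91b}, the one-sided tilting complex of $\bar A$-modules underlying $T_0$ lifts to a tilting complex of $A$-modules, whose opposite endomorphism algebra $B'$ is $\cO$-free and reduces to $\bar B$. This is the restriction of a two-sided tilting complex $T$ of $A$-$B'$-bimodules \cite{Ric91a}, and $B'$ is symmetric \cite{Zim}. Since $\bar T$ and $T_0$ agree as complexes of $\bar A$-modules, they differ by an invertible $\bar B$-$\bar B$-bimodule \cite[Section 2]{RZ}.

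The complex $T^\vee\ot_AM$ is stably isomorphic to a bimodule $L$ without projective summands, which induces a stable equivalence of Morita type between $B'$ and $B$. Its reduction $\bar L$ is stably isomorphic to an invertible bimodule. Moreover, $\bar L$ has no projective summands, as these would lift and split off $L$. So $\bar L$ is invertible.

Comparing ranks, we see that the projective summands in $L\ot_BL^\vee$ and $L^\vee\ot_{B'}L$ vanish, so $L$ is invertible too. Hence $T\ot_{B'}L$ is a two-sided tilting complex, and it is stably isomorphic to $M$. This completes the proof of Theorem \ref{lift}.

\Par{Cancelling the factor $\cO C$.} We prove Theorem \ref{iff}. Put $A:=A_0\ot\cO C$ and $B:=B_0\ot\cO C$. A derived equivalence between $A_0$ and $B_0$ yields one between $A$ and $B$, and hence a stable equivalence of Morita type \cite{Ric91a}.

Conversely, suppose that $A$ and $B$ are stably equivalent of Morita type. By Theorem \ref{lift} there is a derived equivalence between them, and we use it to identify $Z(A)$ with $Z(B)$. Let $g_A$ and $g_B$ be generators of the two copies of $C$, regarded as elements of this common centre.

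Let $w$ be a central element with $w^q=1$. Modulo the radical of the local ring $Z(A_0)$, it becomes
$$1+\ell_A(w)(g_A-1)+(\text{higher powers of }g_A-1)\ \in\ kC,$$
with $\ell_A(w)\in k$. Define $\ell_B(w)$ in the same way. Then $\ell_A$ and $\ell_B$ are group homomorphisms to $(k,+)$, and $\ell_A(g_A)=\ell_B(g_B)=1$. Hence at least one $w\in\{g_A,\,g_B,\,g_Ag_B\}$ satisfies both $\ell_A(w)\neq0$ and $\ell_B(w)\neq0$.

For this $w$, the homomorphism $A_0\ot\cO C\to A$ fixing $A_0$ and sending a generator of $C$ to $w$ is onto after reduction to $k$. So it is an isomorphism, and the same holds for $B$. Thus $A=A_0\ot\cO\langle w\rangle$ and $B=B_0\ot\cO\langle w\rangle$.

Let $T$ be the associated tilting complex of projective $A$-modules. Then $\End^\bullet_A(T)$ is a bounded complex of projective $\cO\langle w\rangle$-modules. Its only cohomology is $B^\op$, which is free over $\cO\langle w\rangle$, so the complex is split. Consequently the complex $T/(w-1)T$ over $A/(w-1)A\cong A_0$ has no non-zero morphisms to its non-trivial shifts, and its opposite endomorphism algebra is $B/(w-1)B\cong B_0$. It generates the perfect complexes, because $T$ does. So it is a tilting complex, and $A_0$ and $B_0$ are derived equivalent.

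\Par{Conclusion.} It remains to deduce Corollary \ref{broue}. The block $A\ot\cO C_p$ of $G\times C_p$ has the abelian defect group $P\times C_p$, and its Brauer correspondent is $B\ot\cO C_p$. So part a) follows from Theorem \ref{iff}.

For part b), recall that $B$ is Morita equivalent to a twisted group algebra $\cO_\gamma[P\rtimes E]$, with $\gamma$ inflated from $E$; see \cite{Kue}. As $E$ is a $p'$-group, we have $P=[P,E]\times C_P(E)$, and so
$$\cO_\gamma[P\rtimes E]\ \cong\ \cO_\gamma\bigl[[P,E]\rtimes E\bigr]\ot\cO C_P(E).$$
If $C_P(E)\neq\{1\}$, then this algebra has a tensor factor $\cO C$, and Theorem \ref{lift} applies.

\Par{Question.} If $C_P(E)=\{1\}$, then no non-trivial translation commutes with $E$, and the argument of Section \ref{setting} cannot get started. Does a stable equivalence of Morita type between $A$ and $B$ still force a derived equivalence in this case? A positive answer for $P\cong C_3\times C_3$, together with Rouquier's stable equivalences in rank two \cite{Rou01}, would settle Brou\'e's Conjecture for this defect group.

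\end{document}
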